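\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\Oh}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\I}{\mathcal{I}}

\title{Offline Dynamic Planar Reachability in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study reachability queries in a directed planar graph that changes by arbitrary planarity-preserving edge insertions and deletions. The best known bounds per operation, due to Karczmarz and W{\l}odarczyk, are $\Oh(n^{0.49})$ offline and $\Oh(n^{0.664})$ online. We improve both with deterministic algorithms.
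\begin{enumerate}
\item Offline, a sequence of $t$ operations can be processed in time $(n+t)\log^{\Oh(1)}n$, which is optimal up to logarithmic factors. Consequently, the discrete Fr\'echet distance under translation can be computed in time $\Ot(n^4)$, matching its conditional lower bound.
\item Online, we obtain amortized update time and worst-case query time $\Ot(\sqrt n)$. Such a bound was known only for a fixed embedding.
\end{enumerate}
Both results follow from a compression theorem. Every plane digraph with $k$ terminals has a planar reachability emulator that can be described by $\Oh(k)$ integers. Such descriptions can be glued together and compressed again in time near-linear in their length.
\end{abstract}

\section{Introduction}

In fully dynamic reachability, a digraph $G$ on $n$ vertices is modified by edge insertions and deletions, and between the modifications we are asked whether one given vertex can reach another. An \emph{online} algorithm answers each query before seeing the next operation. An \emph{offline} algorithm receives the whole sequence in advance. For general sparse digraphs, conditional lower bounds exclude subpolynomial time even offline~\cite{AW14}. We consider the case in which $G$ stays planar.

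Static planar digraphs have optimal reachability oracles~\cite{Tho04,HRT15}. In the dynamic case, Subramanian~\cite{Sub93} obtained time $\Ot(n^{2/3})$ per operation. Diks and Sankowski~\cite{DS07} obtained $\Ot(\sqrt n)$ under the assumption that insertions respect a fixed embedding. For offline corner-to-corner reachability in acyclic grids, Bringmann, K\"unnemann, and Nusser~\cite{BKN21} achieved $\Ot(n^{1/3})$.

\subsection{The remaining barriers}

The closest work to ours is that of Karczmarz and W{\l}odarczyk~\cite{KW26}. Using set systems of bounded VC dimension, they gave an offline algorithm with total time $\Ot(n+t\cdot n^{0.49})$ for $t$ operations, and a randomized online data structure with amortized update time and query time $\Oh(n^{0.664})$. They observed that their offline analysis cannot go below the exponent $2/5$. They proposed two goals: subpolynomial time offline, and an online bound closer to $\sqrt n$. We reach both; see Table~\ref{tab}.

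\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
model & time & reference\\\hline
online & $n^{2/3}$ & \cite{Sub93}\\
online, randomized & $n^{0.664}$ & \cite{KW26}\\
online, fixed embedding & $n^{1/2}$ & \cite{DS07}\\
\textbf{online} & $n^{1/2}$ & \textbf{Theorem~\ref{thm:online}}\\\hline
offline & $n^{0.49}$ & \cite{KW26}\\
offline, acyclic grids & $n^{1/3}$ & \cite{BKN21}\\
\textbf{offline} & $\mathrm{polylog}(n)$ & \textbf{Theorem~\ref{thm:offline}}\\\hline
\end{tabular}
\caption{Time per operation, allowing amortization. Polynomial bounds omit logarithmic factors.}\label{tab}
\end{table}

\subsection{Our main theorems}

\begin{theorem}\label{thm:offline}
Given an $n$-vertex planar digraph and a sequence of $t$ operations, each a planarity-preserving edge update or a reachability query, one can answer all the queries in deterministic time $(n+t)\log^{\Oh(1)}n$.
\end{theorem}

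Through the reduction in~\cite{BKN21}, this improves their $\Ot(n^{14/3})$-time algorithm for the following problem. It also matches their lower bound of $n^{4-o(1)}$ under the Strong Exponential Time Hypothesis.

\begin{corollary}\label{cor:frechet}
The discrete Fr\'echet distance under translation of two $n$-point curves in the plane can be computed in time $\Ot(n^4)$.
\end{corollary}

Our second theorem covers the online setting and interpolates between the two models.

\begin{theorem}\label{thm:online}
There is a deterministic data structure for an initially edgeless $n$-vertex digraph under planarity-preserving edge updates, with initialization time $\Ot(n)$, amortized update time $\Ot(\sqrt n)$, and worst-case query time $\Ot(\sqrt n)$. More generally, let $1\le b\le n$. If the operations arrive in batches of $b$, each to be answered before the next arrives, then $t$ operations take total time $\Ot(n+t\sqrt{n/b})$.
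\end{theorem}

We do not obtain subpolynomial time online; this remains open (Section~\ref{sec:conclusion}).

\subsection{Repeated sparsification}

A \emph{reachability emulator} is a digraph with the same reachability as $G$ among $k$ terminals. A standard recursion over time~\cite{Epp94,CGHPS20} gives fast offline algorithms whenever small emulators can be modified and then compressed again. Planar digraphs have emulators of size $\Ot(k)$~\cite{Tho04,KKS05}, but these are not planar, so their construction cannot be repeated. Planar emulators may need $\Omega(k^2)$ vertices~\cite[Theorem~3]{KW26}; see also~\cite{GHP20}.

This lower bound counts vertices, and it leaves room for large planar emulators with short descriptions. We use \emph{rail networks}: plane digraphs made of disjoint directed paths, called \emph{rails}, joined by families of parallel edges, called \emph{ladders}. Each rail and each ladder is described by $\Oh(1)$ integers, and the \emph{size} of a network is the length of this description. Terminals are half-edges, called \emph{stubs}. One network \emph{replaces} another if it has the same reachability among stubs and fits into every planar context of the other. Section~\ref{sec:prelim} gives the formal definitions.

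\begin{theorem}\label{thm:compress}
Given a plane rail network $D$ of size $m$ with $k\ge 2$ stubs, one can compute in deterministic time $\Ot(m)$ a rail network of size $\Oh(k)$, with $k^{\Oh(1)}$ vertices, that replaces $D$.
\end{theorem}

\paragraph{Earlier ideas.}
Describing planar reachability by extremal paths goes back to Kameda~\cite{Kam75}; see also~\cite{HRT15}. Counting changes of direction by Euler's formula is standard in upward planarity~\cite{BDLM94}, and classes of parallel edges in acyclic planar digraphs with few sources were used in~\cite{SBV10}. Pushing a path across faces is familiar from planar flows~\cite{KNK93}. Ladder widths are a form of normal coordinates, for which polynomial-time tracing algorithms are known~\cite{AHT06,EN13}; our near-linear tracing uses independent sets in the manner of Kirkpatrick~\cite{Kir83}. Repeatedly shrinking the pieces of an $r$-division follows Chang, Krauthgamer, and Tan~\cite{CKT22}. The online algorithm is an instance of separator-based sparsification~\cite{EGIS96}, with updates batched as in~\cite{BKN21}. Changes of embedding are supplied by the algorithm of Holm and Rotenberg~\cite{HR20}.

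\paragraph{Organization of the paper.}
Section~\ref{sec:overview} is an informal overview and Section~\ref{sec:prelim} introduces rail networks. Sections~\ref{sec:structure}--\ref{sec:local} prove Theorem~\ref{thm:compress}. Sections~\ref{sec:offline} and~\ref{sec:online} contain the offline and online algorithms.

\section{Overview}\label{sec:overview}

\subsection{Few rails suffice}

Remove the useless vertices of a plane digraph with $k$ terminals and contract its cycles. By Euler's formula, all but $\Oh(k)$ faces are now bounded by two directed paths with common endpoints. A path can be pushed to the right across such a face. When no push is possible, the path first follows rightmost outgoing edges and then rightmost incoming edges. So we can trace $\Oh(k)$ rails backwards along rightmost incoming edges and keep, besides these, essentially only the rightmost outgoing edges. The latter enter the rails from the left and leave them to the right.

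\subsection{Compressing a description}

We cannot afford to run this procedure on a network given by its description. Instead we alternate two steps.

The \emph{local} step cuts the description into pieces of constant size $r$ and runs the procedure in each piece. Only boundedly many rows of parallel edges in a piece behave differently, so this takes constant time per piece. The number of rails drops by a factor of order $\sqrt r$, while the number of ladders may grow by a constant factor.

The \emph{global} step reduces the number of ladders to the order of the number $N$ of rails and stubs. It follows $\Oh(N)$ routes through the network and discards all edges that they do not use. The routes may cross $\Omega(N^2)$ rails in total, but we only need to \emph{count} the routes passing between consecutive landmarks. We do so in near-linear time, by eliminating the rails in $\Oh(\log N)$ rounds.

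\subsection{Changing the embedding}

An insertion may force a part of the graph to be mirrored, which exchanges left and right. We therefore store the graph together with its mirror image. Mirroring a part then amounts to exchanging it with its twin, which changes $\Oh(1)$ edges.

\section{Preliminaries}\label{sec:prelim}

We use a RAM with $\Theta(\log n)$-bit words. All graphs, including implicitly described ones, have $n^{\Oh(1)}$ vertices, and $\Ot$ hides factors polylogarithmic in $n$. The input digraph has no loops or repeated edges. We write $u\leadsto v$ if $u$ reaches $v$. Subscripts, as in $\Oh_r(\cdot)$, indicate dependence of the hidden constant.

\subsection{Networks}

A \emph{network} is a directed multigraph with a clockwise order of the half-edges around each vertex. Some half-edges belong to no edge. They are called \emph{stubs}; each has a name and is incoming or outgoing. We draw a stub as a pendant edge. A network is \emph{plane} if the clockwise orders embed each of its connected components in the sphere. A \emph{corner} is a place between consecutive half-edges around a vertex or around the tip of a stub.

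\emph{Gluing} an outgoing stub to an incoming stub turns them into an edge, and \emph{ungluing} is the reverse. \emph{Dropping} a stub erases it. Ungluing and dropping keep a network plane.

\begin{definition}
A network $D'$ \emph{replaces} $D$ if they have the same stubs and
\begin{enumerate}
\item an incoming stub reaches an outgoing stub in $D'$ exactly when it does so in $D$;
\item for every network $H$, every set of gluings that turns the disjoint union $D\sqcup H$ into a plane network does the same for $D'\sqcup H$.
\end{enumerate}
\end{definition}

This relation is transitive. It is preserved by disjoint unions and by gluing or dropping the same stubs in both networks. The second condition holds if $D'$ is obtained from $D$ by the following \emph{safe operations}, in which directions play no role:
\begin{itemize}
\item deleting an edge, or a vertex without half-edges;
\item contracting a non-loop edge, or the inverse operation of splitting a vertex;
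\item adding a parallel copy next to an edge;
\item expanding a vertex into a cycle that bounds a new face.
\end{itemize}
Indeed, each of them can be performed in any planar context.

\subsection{Rail networks}

\begin{definition}
A directed path is a \emph{loose rail} if the clockwise order around each of its vertices is as follows, with absent items skipped: the incoming path edge, the other incoming half-edges (\emph{entries}), the outgoing path edge, the other outgoing half-edges (\emph{exits}). It is a \emph{rail} if each vertex has at most one entry and at most one exit.
\end{definition}

Thus entries lie on the left and exits on the right, and both are ordered along the path. A loose rail is made into a rail by splitting each offending vertex into a path that carries first its entries and then its exits.

A \emph{rail network} is a network whose vertices are partitioned into rails. Edges outside the rails are \emph{rungs}. Let $A[i]$ be the $i$-th vertex of a rail $A$. A \emph{ladder} of width $w\ge1$ is a set of rungs
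\[
\{(A[i+h],\,B[j+h]) : 0\le h<w\},
\]
where possibly $A=B$. We represent a rail network by the lengths of its rails, the positions of its stubs, and a partition of its rungs into ladders. Its \emph{size} is the total number of rails, stubs, and ladders. Gluing two stubs creates a ladder of width one.

Contracting every rail gives the \emph{outline} of the network. Around a vertex of the outline we see the entries from first to last, followed by the exits from last to first. In particular, the outline does not depend on how entries and exits interleave along a rail.

A rung $e'$ \emph{follows} a rung $e$ if it uses both the next exit after $e$ and the next entry after $e$. In the outline they then bound a face of length two. A \emph{bundle} is a maximal sequence of rungs, each following the previous one. Every ladder is contained in a bundle. If two rail networks have the same outline except for the positive numbers of rungs in their bundles, then they are related by safe operations.

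\begin{lemma}\label{lem:bundles}
A plane rail network with $N$ rails and stubs in total has $\Oh(N)$ bundles.
\end{lemma}
\begin{proof}
Consider the outline. At most $2N$ of its corners lie at an end of a rail or at the tip of a stub; call them outer. A face of length one has an outer corner. A face of length two without outer corners is bounded by two rungs, one following the other; call such a face thin. Faces of length at most two that are not thin have total length at most $4N$. Euler's formula gives $\sum_f(|f|-2)\le2N$, so faces of length at least three have total length at most $3(2N+2N)$. The last rung of each bundle has on its left a face that is not thin.
\end{proof}

\begin{definition}
A rail network is \emph{tame} if, for every $r$, every directed walk that consists of rungs and meets at most $r$ rails has at most $2^r+1$ vertices.
\end{definition}

\subsection{Separators}

We use the following bounded-degree forms of the Lipton--Tarjan theorems.

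\begin{theorem}[\cite{LT79,LT80}]\label{thm:sep}
Let $H$ be a planar graph with $m\ge2$ vertices and maximum degree $\Oh(1)$. In time $\Oh(m\log m)$ one can
\begin{enumerate}
\item[(a)] partition its vertices into two parts of size $\Omega(m)$ joined by $\Oh(\sqrt m)$ edges;
\item[(b)] for a given $r$, find $\Oh(m/\sqrt r)$ edges whose removal leaves components of at most $r$ vertices.
\end{enumerate}
\end{theorem}

\section{Covering a network by few rails}\label{sec:structure}

In this section networks are given explicitly. A \emph{port} is a directed path that begins with an incoming stub, ends with an outgoing stub, and is of one of two kinds. At a \emph{source port}, all other half-edges are outgoing and lie on its right. At a \emph{target port}, all other half-edges are incoming and lie on its left.

\begin{lemma}\label{lem:structure}
Let $K$ be a plane network with $p$ stubs and a given set of disjoint ports. One can compute safe operations that turn $K$ into a network whose vertices are partitioned into $\Oh(p)$ loose rails. Reachability among stubs and port vertices is preserved, and each port keeps its vertices, its edges, and its kind.
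\end{lemma}
\begin{proof}
\textbf{Step 1: dead vertices and cycles.}
Delete every vertex that lies on no walk from an incoming stub to an outgoing stub. A stub at such a vertex is first split off onto a vertex of its own, which is a rail and is set aside. Then contract each strongly connected component and delete the loops. Port vertices survive uncontracted, since they lie on a path between stubs and on no cycle. The network is now acyclic, and each vertex has an incoming and an outgoing half-edge.

A corner is a \emph{switch} if it lies between two incoming half-edges, between two outgoing half-edges, or at the tip of a stub. Let $s(f)$ be the number of switches of a face $f$, and let $a(v)$ be the number of corners at a vertex $v$ that are not switches. Both numbers are even. We have $a(v)\ge2$, and $s(f)\ge2$ by acyclicity. Consider a component with $q$ stubs. Counting stubs as edges, it has twice as many corners as edges, so Euler's formula yields
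\[
\sum_v(a(v)-2)+\sum_f(s(f)-2)=2q-4.
\]
Therefore
\begin{equation}\label{eq:index}
\sum_{v:\,a(v)>2}a(v)\le4q\qquad\text{and}\qquad\sum_{f:\,s(f)>2}s(f)\le4q.
\end{equation}

\medskip\noindent\textbf{Step 2: alternating vertices.}
Let $a(v)>2$. The half-edges at $v$ form $a(v)$ maximal runs of equal direction. Split each run off onto a new vertex, joined to $v$ by one edge of that direction. Unglue these edges, expand $v$ into a directed cycle with one stub per vertex, and set the cycle aside. It will be glued back at the end, and each of its vertices is a loose rail by itself.

By~\eqref{eq:index}, we set aside $\Oh(p)$ vertices and the remaining network has at most $5p$ stubs. It is still acyclic, and now $a(v)=2$ everywhere. Drawing the incoming half-edges of a vertex below it and the outgoing ones above it, we can speak of the \emph{rightmost} incoming and outgoing half-edges.

\medskip\noindent\textbf{Step 3: deleting edges.}
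Call an edge \emph{special} if it is incident with a switch of a face $f$ with $s(f)>2$. Applying~\eqref{eq:index} again shows that there are $\Oh(p)$ special edges. Let $W$ consist of their endpoints and of all vertices with stubs. Let $F$ be the smallest superset of $W$ that contains, with each vertex, the tail of its rightmost incoming half-edge whenever that half-edge belongs to an edge. Let $T$ be the set of these rightmost incoming edges of vertices in $F$. Every port has its vertices in $F$ and its edges in $T$.

Keep the edges of $T$, the special edges, and the rightmost outgoing half-edge of every vertex. Delete all other edges.

\begin{claim}
If $u,v\in F$ and $u\leadsto v$ before the deletion, then $u\leadsto v$ after it.
\end{claim}
\begin{proof}
By induction on the distance between $u$ and $v$ in a topological order, we may assume that $u\ne v$ and that no $u$--$v$ path has an internal vertex in $F$.

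In the component of $u$, fix a face $f_0$ containing a stub and fix a $u$--$v$ path $P_0$. For each $u$--$v$ path $P$, the cycle $P-P_0$ is a unique integer combination of clockwise face boundaries in which $f_0$ has coefficient zero. Choose $P$ that minimizes the sum of the coefficients.

Suppose that $P$ leaves a vertex $x$ by an edge that is not rightmost, and later enters a vertex $y$ by an edge that is not rightmost. Choose such $x$ and $y$ closest on $P$. At all vertices between them, $P$ uses the rightmost incoming and outgoing edges. Hence the subpath $P[x,y]$ runs along a single face $f$ on its right, between two consecutive switches of $f$.

If $s(f)=2$, then $f$ contains no stub, and the rest of its boundary is another directed $x$--$y$ path. Using that path instead of $P[x,y]$ lowers the sum of the coefficients by one, a contradiction. Thus $s(f)>2$ and the first edge of $P[x,y]$ is special. Both its endpoints are in $F$, so it is the only edge of $P$, and it is kept.

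Suppose now that there is no such pair $x,y$. Let $z$ be the last vertex that $P$ enters by an edge that is not rightmost, or let $z=u$ if there is none. Then $P[u,z]$ consists of rightmost outgoing edges. The path $P[z,v]$ consists of rightmost incoming edges, so it lies in $T$. All these edges are kept.
\end{proof}

\noindent\textbf{Step 4: forming rails.}
Each vertex outside $F$ now has exactly one outgoing edge, and this edge is not in $T$. Contract these edges. This leaves one vertex for each element of $F$, with the same reachability among them, and each edge of $T$ is still rightmost at its head.

The edges of $T$ form a forest of out-trees whose roots and leaves lie in $W$. Cut this forest by removing from it the edges that leave a vertex of $W$ or a vertex with at least two children. This partitions $F$ into $\Oh(|W|)=\Oh(p)$ paths. At a vertex that is not first on its path, the path edge is the rightmost incoming one. At a vertex that is not last, the only possible outgoing half-edge besides the path edge is the rightmost one. So the paths are loose rails.
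\end{proof}

\section{Reducing the number of ladders}\label{sec:global}

This section proves the following lemma, which is the global step.

\begin{lemma}\label{lem:global}
Let $D$ be a plane rail network of size $M$ with $N\ge2$ rails and stubs in total. In time $\Ot(M)$ one can compute a tame rail network of size $\Oh(N)$, with $N^{\Oh(1)}$ vertices, that replaces $D$.
\end{lemma}

Append a new last vertex to each rail, and contract every rail edge whose tail has no exit. This changes neither the outline nor the reachability among stubs. We call the resulting vertices \emph{points} and number them along each rail. Every point except the last one of its rail has exactly one exit, and a point may have several entries. If the exit of $x$ is a rung, let $\phi(x)$ be its head. The tails of a bundle form an interval on which $\phi$ is nondecreasing.

A \emph{cell partition} of a partial map on points is a partition of its domain into intervals, called \emph{cells}, with two properties. First, each cell is mapped into one rail by a translation or by a constant map. Second, each rail edge is \emph{spanned} by at most one cell, where a cell spans an edge if its image contains both endpoints.

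The map $\phi$ has a cell partition with $\Oh(M)$ cells. To obtain it, cut each ladder of $D$ wherever its heads cross the boundary of an interval occupied by the tails of a ladder or by an outgoing stub. The second property holds because each vertex of $D$ had at most one entry.

\subsection{Eliminating rails}

We define sets of rails $\R_0\supset\R_1\supset\cdots$ and partial maps $\phi_i$ on the points of $\R_i$. Initially $\R_0$ contains all rails and $\phi_0=\phi$. Round $i$ proceeds as follows.

\begin{enumerate}
\item Let $Q_i$ be the simple graph on $\R_i$ in which two distinct rails are adjacent if $\phi_i$ maps a point of one into the other. Choose an independent set $\I_i$ by repeatedly taking a vertex of minimum degree and discarding its neighbors. The rails of $\I_i$ have \emph{level} $i$. Put $\R_{i+1}=\R_i\setminus\I_i$.
\item Let $A\in\I_i$. Whenever $z$ and $\phi_i(z)$ both lie on $A$ and $\phi_i(z)<z$, color red the edges of $A$ between them. For $y\in A$, let $c(y)$ be the first point of the maximal red subpath containing $y$, or $y$ itself if there is none.
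\item For $y\in A\in\I_i$, put $\psi_i(y)=\phi_i(c(y))$ if this is defined and does not lie on $A$. By independence, it then lies on a rail of $\R_{i+1}$.
\item For a point $x$ of $\R_{i+1}$, put $\phi_{i+1}(x)=\phi_i(x)$ if this lies on a rail of $\R_{i+1}$, and $\phi_{i+1}(x)=\psi_i(\phi_i(x))$ otherwise. If either map is undefined at its argument, so is $\phi_{i+1}(x)$.
\end{enumerate}

By induction, $x\leadsto\phi_i(x)$ and every red edge lies on a closed walk. Hence $y\leadsto c(y)$. On each rail, $c$ is nondecreasing and $c(c(y))=c(y)\le y$. Moreover,
\begin{equation}\label{eq:forward}
\text{if } y=c(y) \text{ and } \phi_i(y) \text{ lie on the same rail of level } i, \text{ then } c(\phi_i(y))\ge y.
\end{equation}
Indeed, $\phi_i(y)<y$ would make the edge entering $y$ red. So $\phi_i(y)\ge y$, and $c$ is nondecreasing.

\begin{claim}\label{cl:rounds}
There are $\Oh(\log N)$ rounds. Each $\phi_i$ has a cell partition with $\Oh(M)$ cells, and all rounds can be performed in time $\Ot(M)$.
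\end{claim}
\begin{proof}
We first show that $Q_i$ is planar. Contract every rail of $\R_i$. On the rails of lower level, contract the red edges, delete the other rail edges, and keep only the exits of points with $c(y)=y$. Each vertex coming from these lower rails now has at most one outgoing edge. Following these edges leads to at most one rail of $\R_i$; contract the vertex into that rail if there is one. The point $\phi_i(x)$ is found by taking the exit of $x$ and then following exactly these edges. Thus $Q_i$ is a subgraph of a minor of $D$. It follows that $|\I_i|\ge|\R_i|/6$.

Next we show that the number of cells does not increase. Let $A\in\I_i$, and call a cell on $A$ a loop cell if $\phi_i$ maps it into $A$. A loop cell colors at most one subpath red, and that subpath ends at the last point of the cell. So there are at most as many maximal red subpaths as loop cells, and each ends in a loop cell. Consequently, the red subpaths cover a possibly empty suffix of every other cell. As cells of $\psi_i$ on $A$, take the uncovered prefixes of those other cells, and the maximal red subpaths on which $\psi_i$ is defined. On the latter, $\psi_i$ is constant. These are no more numerous than the cells of $\phi_i$ on $A$.

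To obtain cells for $\phi_{i+1}$, take each cell $I$ on $\R_{i+1}$ that is mapped to a rail of $\I_i$, and cut it according to the cells $J$ of $\psi_i$ met by its image. For every such $J$ except the first, $I$ spans the edge just before $J$. Only one cell spans that edge, so each $J$ is responsible for at most one additional cell.

The resulting maps are translations or constants. If a new cell spans an edge, then so does its cell $J$, and the preimage of that edge in $J$ is spanned by its cell $I$. Hence each edge is still spanned at most once. All steps take time $\Ot(M)$ per round, using sorting and binary search.
\end{proof}

\subsection{Routes}

The \emph{route launched at} a point $y$ is the sequence of \emph{visits}
\[
y_0=c(y),\qquad y_{j+1}=c(\phi(y_j)).
\]
A visit to a rail of level $i$ is \emph{closing} if the preceding visit of the route to $\R_i$ was to the same rail. All other visits are \emph{open}. The route ends at its first closing visit, or at a point where $\phi$ is undefined.

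\begin{claim}\label{cl:routes}
After an open visit to a point $x$ of $\R_i$, the route visits $\R_i$ again if and only if $\phi_i(x)$ is defined. The next such visit is to $c(\phi_i(x))$. Furthermore, a sequence of consecutive open visits that meets at most $r$ different levels has length less than $2^r$.
\end{claim}
\begin{proof}
The first statement holds for $i=0$. Assume it for $i$, and let $x$ be a point of $\R_{i+1}$. The only nontrivial case is that $y=c(\phi_i(x))$ lies on a rail $A\in\I_i$. The visit to $y$ is open. If $\phi_i(y)$ is undefined, there is no further visit to $\R_i$. If it lies on $A$, the next visit to $\R_i$ is closing. Otherwise that visit is to $c(\phi_i(y))$, on a rail of $\R_{i+1}$. This agrees with the definition of $\phi_{i+1}$.

For the second statement, let $i$ be the highest level in the sequence. Two consecutive visits to $\R_i$ within the sequence would both be to $\I_i$. By independence they would be to the same rail, so the second would be closing. Thus level $i$ occurs only once, and we apply induction to the parts before and after it.
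\end{proof}

In particular, each route has $N^{\Oh(1)}$ visits. We launch one route at the point of each incoming stub, and one at the head of the first rung of each bundle. By Lemma~\ref{lem:bundles}, there are $\Oh(N)$ routes.

\begin{claim}\label{cl:count}
In time $\Ot(M)$ one can find the last points of all routes and build a structure that returns, in time $\Ot(1)$, the total number of visits to any given interval of a rail.
\end{claim}
\begin{proof}
We follow each route by jumps. From an open visit to a point $x$ of level $i$, jump to $c(\phi_j(x))$ for the largest $j\le i$ such that $\phi_j(x)$ is defined. Stop if there is no such $j$ or if the new visit is closing. By Claim~\ref{cl:routes}, a jump with $j=i$ either raises the level or is closing. A jump with $j<i$ lands on level $j$, and the route never visits $\R_{j+1}$ afterwards. So the levels first increase and then decrease, and $\Oh(\log N)$ jumps reach the end. The increasing part gives the first visit to each $\R_i$.

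Closing visits are now known explicitly. Let $\nu(y)$ be the total number of open visits to $y$ and to earlier points of its rail $A\in\I_i$. An open visit to $A$ is either the first visit of its route to $\R_i$, or the next visit to $\R_i$ after an open visit to a point of $\R_{i+1}$. Visits of the first kind are counted in a sorted list.

For the second kind, let $y'$ be the last point of $A$ with $c(y')\le y$. We must count the open visits to points $x$ of $\R_{i+1}$ with $\phi_i(x)\in A$ and $\phi_i(x)\le y'$. These points consist of all cells on $\R_{i+1}$ whose images in $A$ end at or before $y'$, together with a prefix of at most one more cell, the one spanning the edge after $y'$.

Process the levels in decreasing order. For each $A\in\I_i$, sort these cells by the ends of their images, evaluate $\nu$ just before and at the end of each cell, and store prefix sums of the differences. Then $\nu(y)$ requires $\Oh(1)$ binary searches and at most one evaluation of $\nu$ on a higher level. Each evaluation therefore takes time $\Ot(1)$, and the preprocessing uses $\Ot(M)$ evaluations.
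\end{proof}

\subsection{The new network}

The network $D'$ has one rail for each rail of $D$, and each of its vertices has a \emph{position}, which is a point of that rail. Its rungs and stubs are as follows.
\begin{itemize}
\item For each step of each route from $x$ to $c(\phi(x))$, there is one copy of the rung of $x$. There is one additional copy of the first rung of each bundle. A copy of the rung of $x$ \emph{departs} from $x$ and \emph{arrives} at $c(\phi(x))$.
\item An incoming stub at $y$ arrives at $c(y)$. An outgoing stub at $x$ departs from $x$.
\end{itemize}
Order the entries and the exits of each rail as in $D$, with copies placed side by side. Since $c$ is nondecreasing, both orders are consistent with positions. The number of arrivals at a point equals the number of visits to it.

Call a point \emph{exceptional} if it is the first tail of a bundle, has an outgoing stub, or is the last point of a route. There are $\Oh(N)$ exceptional points. For each of them, create one vertex per arrival, followed by one vertex per departure. At any other point the numbers of arrivals and departures are equal; pair them in order and create one vertex per pair. Join the vertices of each rail in order of position, and discard empty rails.

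\begin{claim}
$D'$ replaces $D$.
\end{claim}
\begin{proof}
Apart from isolated vertices, the outlines differ only in the positive numbers of rungs in their bundles. So $D'$ is obtained by safe operations. Mapping vertices to positions and using $y\leadsto c(y)$ shows that every reachability between stubs in $D'$ also holds in $D$.

For the converse, fix an incoming stub $s$. Call a point \emph{hit} if, in $D'$, the stub $s$ reaches a vertex carrying an arrival at that point. If a route steps from a hit point, then its next point is hit as well. Call a route \emph{live} if its first point is hit; then all its points are hit. The route launched for $s$ is live.

We show that for every point $z$ with $s\leadsto z$ in $D$, some live route visits a point $y\le z$ on the same rail. This holds for the point of $s$ and is preserved along rail edges. Consider a rung from $z$ to $\phi(z)$, and let $x$ be the first tail of its bundle. Let $y\le z$ be the earliest point of this rail visited by a live route.

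If $y<x$, then $s$ reaches the departures from $x$. So the route launched for this bundle is live, and it visits $c(\phi(x))\le\phi(z)$. Otherwise $y$ is a tail in the same bundle as $z$. Take the first visit of a live route to $y$. It is open: if it were closing, then by~\eqref{eq:forward} the preceding visit to this rail would be at or before $y$, contrary to our choices. The route therefore continues to $c(\phi(y))\le\phi(z)$.

Finally, if an outgoing stub lies at $z$ and $s\leadsto z$, then some $y\le z$ is hit. As $z$ is exceptional, the stub comes after all arrivals at $y$, and $s$ reaches it in $D'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:global}]
It remains to check size, running time, and tameness. Successive rungs of a bundle of $D'$ have consecutive tails and consecutive heads, except where they are separated by vertices of an exceptional point. Each exceptional point causes at most two such interruptions. Hence $D'$ has $\Oh(N)$ ladders. It has $N^{\Oh(1)}$ vertices by the bound on the lengths of routes.

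Use Claim~\ref{cl:count} to count the visits to each exceptional point and to each of the $\Oh(N)$ intervals between them. Together with the ends of the routes, these counts give the number of rungs in each bundle and the sequence of vertex types along each rail, in run-length form. Prefix sums then give the description of $D'$.

Let $v_0,\dots,v_q$ be a walk of rungs in $D'$. Its internal vertices have both an entry and an exit, so no route ends at their positions. Some route visits the position of $v_1$, and it must continue through the positions of $v_2,\dots,v_q$. All but possibly the last of these visits are open. If the walk meets at most $r$ rails, then Claim~\ref{cl:routes} gives $q-1<2^r$. Thus $D'$ is tame.
\end{proof}

\section{Reducing the number of rails}\label{sec:local}

We now turn to the local step.

\begin{lemma}\label{lem:local}
There is an absolute constant $C$ such that the following holds for every fixed $r\ge1$. Given a tame plane rail network $D$ of size $m$ with $k$ stubs, one can compute in time $\Ot_r(m)$ a rail network that replaces $D$, has size $\Oh_r(m)$, and has at most $C(k+m/\sqrt r)$ rails.
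\end{lemma}
\begin{proof}
\textbf{Bounding the degrees.}
The exits of a rail come in groups, each belonging to one ladder or one stub. If there are at least three groups, let $S$ be the suffix of the rail that starts with the second group. Create a new rail $S'$ as a copy of $S$, move the exits of $S$ to their copies, and join $S$ to $S'$ by a ladder. Repeat with $S'$. Treat entries symmetrically, using prefixes. In the outline this splits a vertex and multiplies the new edge, so it is safe. It also preserves reachability.

We obtain $\Oh(m)$ rails, each incident with at most four ladders or stubs. Consider a walk of rungs meeting at most $r$ rails. Its vertices on original rails form a walk of rungs in $D$. Before, between, and after those vertices there are at most $r$ vertices on new rails at a time. By tameness, the walk has length $\Oh_r(1)$.

\medskip\noindent\textbf{Cutting into pieces.}
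Apply Theorem~\ref{thm:sep}(b) to the planar graph whose vertices are rails and whose edges are ladders. It selects $\Oh(m/\sqrt r)$ ladders. In each selected ladder, subdivide all rungs twice. Join the first subdivision vertices into a new rail $X$ and the second ones into a new rail $Y$. In the outline this subdivides a class of parallel edges, and it preserves reachability.

Temporarily remove each \emph{middle ladder} from $X$ to $Y$, and attach temporary stubs at both ends of $X$ and of $Y$. Then $X$ is a target port and $Y$ is a source port. The network falls into \emph{pieces} of size $\Oh(r)$, with $\Oh(k+m/\sqrt r)$ stubs in total. Walks of rungs in a piece have length $\Oh_r(1)$.

We want to apply Lemma~\ref{lem:structure} to every piece. Its operations can be performed with the middle ladders in place. They preserve reachability in the whole network, because a path decomposes into middle rungs and paths within pieces between stubs and port vertices. A middle rung leaves a target port on the right and enters a source port on the left, so restoring it keeps loose rails loose. This gives the required number of rails. It remains to process a piece $K$, which may have many vertices, in time $\Oh_r(1)$.

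\medskip\noindent\textbf{Bands.}
In $K$, mark the ends of rails, the vertices with stubs, and the endpoints of the first and last rung of every ladder. Also mark every vertex connected to one of these by rungs. This marks $\Oh_r(1)$ vertices.

A \emph{block} is a maximal unmarked interval of a rail. Either a block has no exits, or one ladder maps it exactly onto another block; the same holds for entries. So the blocks form $\Oh_r(1)$ disjoint grids, which we call \emph{bands}. The columns of a band are blocks and its rows are paths of rungs. The rest of $K$ enters a band only by rail edges into its bottom row, and is entered from it only by rail edges from its top row. The other rows are \emph{inner}.

Call a band \emph{essential} if its first column lies on a source port, its last column lies on a target port, and none of its vertices lies on a cycle of $K$. Delete the rungs in the inner rows of all other bands.

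\begin{claim}
This deletion preserves reachability among stubs and port vertices.
\end{claim}
\begin{proof}
Consider a maximal subpath, within one band, of a path between such endpoints. If it starts in the bottom row, reroute it along that row and then up a column. If it ends in the top row, reroute it up a column and then along that row. Neither uses inner rungs. Otherwise it starts and ends on ports. Unless it stays in one column, it goes from a source port in the first column to a target port in the last column.

In this last case, if the band is not essential, some cycle meets it. The cycle enters the bottom row at a vertex $x$ and then leaves the top row at a vertex $y$. The rest of the cycle is a walk from $y$ to $x$. Its passages through bands can be rerouted as above to avoid inner rungs. We can therefore go up the first column, along the top row to $y$, along this walk to $x$, along the bottom row, and up the last column.
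\end{proof}

Collapse the inner rows of every band into a single row. The resulting network has $\Oh_r(1)$ vertices. The collapse does not change which bands meet cycles, so the same operation on the original piece also identifies the essential bands in time $\Oh_r(1)$. Apply Lemma~\ref{lem:structure} to the collapsed network.

In a nonessential band, the collapse merely contracts paths of vertices of degree two. We undo it afterwards on ports, where these vertices are needed for the middle ladders. For an essential band, we check that the procedure of Lemma~\ref{lem:structure} treats all inner rows alike, regardless of their number.

Steps~1 and~2 leave the band intact. Its grid faces survive and have two switches each. Every switch incident with an edge at an inner vertex belongs to one of these faces. Hence no inner vertex is in $W$. At each vertex above the bottom row, the rightmost incoming edge is the rail edge. So the inner vertices of a column belong to $F$ exactly when its top vertex does. The first and last columns belong to $F$, as they lie on ports. Outside the last column, the rightmost outgoing edge of each vertex is its rung. Steps~3 and~4 therefore keep the columns in $F$ and contract the inner rows into one ladder between each two consecutive kept columns. Nothing else is attached to the inner vertices. Thus we obtain the result for the uncollapsed band by restoring the widths of these ladders.

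Finally, drop the temporary stubs, restore the middle ladders, and turn the loose rails into rails. Only $\Oh_r(1)$ vertices per piece need to be split. Each piece and each middle ladder thus contributes $\Oh_r(1)$ ladders.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compress}]
Suppose that the current network has $N$ rails and stubs. Lemma~\ref{lem:global} gives a tame network of size at most $C'N$, for an absolute constant $C'$. Fix $r$ with $CC'/\sqrt r\le1/2$. Lemma~\ref{lem:local} then gives a network of size $\Oh(N)$ with at most $(C+1)k+N/2$ rails and stubs. After $\Oh(\log m)$ repetitions, each taking time $\Ot(m)$, we have $N=\Oh(k)$. One more application of Lemma~\ref{lem:global} completes the proof. Since that lemma resets the number of vertices to $N^{\Oh(1)}$ in each repetition, all positions fit into $\Oh(1)$ words.
\end{proof}

\section{Offline Dynamic Reachability}\label{sec:offline}

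\subsection{From edge updates to gluings}

A \emph{node} is a vertex with four stubs, named in clockwise order \emph{previous}, \emph{receive}, \emph{send}, and \emph{next}. The first two are incoming and the last two are outgoing, so a node is a loose rail.

In the \emph{gluing problem} we start with $\Oh(n)$ disjoint nodes. An \emph{event} names two stubs and glues them, unglues them, or asks whether the first reaches the second. The network is plane at all times, and stubs named in questions are never glued. We reduce dynamic reachability to this problem using the following result.

\begin{theorem}[{\cite[Theorem~2]{HR20}, built on~\cite{HR17}}]\label{thm:HR}
A planar embedding of an initially edgeless undirected graph on $\Oh(n)$ vertices can be maintained deterministically under planarity-preserving edge updates, in amortized time $\Oh(\log^3n)$ per update. The embedding changes only by deleting an edge, inserting an edge between two corners, and performing a flip. Each change is specified by $\Oh(1)$ corners.
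\end{theorem}

A \emph{flip} takes a subgraph that meets the rest of the graph in one or two vertices and occupies an interval of the cyclic order at each of them. It cuts these intervals out, possibly mirrors the subgraph, and reinserts the intervals at the same vertices. By the time bound, there are $\Ot(1)$ changes per update, amortized.

\begin{lemma}\label{lem:reduction}
A sequence of $t$ operations on an initially edgeless planar digraph $G$ can be translated online, in total time $\Ot(n+t)$, into $\Ot(t)$ events of the gluing problem. A query is translated in constant time into at most two questions.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:HR} to the simple undirected graph underlying $G$. When a vertex first takes part in an update, attach three permanent pendant edges to it. Queries about vertices that have not yet taken part in an update are trivial.

For a half-edge $d$ at a vertex of $G$, let $\rho(d)$ be its clockwise successor. Represent $d$ by two nodes, labeled $(d,+1)$ and $(d,-1)$. For each sign $\sigma$, make the following gluings.
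\begin{itemize}
\item Glue \emph{next} of $(d,\sigma)$ to \emph{previous} of $(\rho^{\sigma}(d),\sigma)$.
\item If $G$ has an edge from the vertex of $d$ to the vertex of the opposite half-edge $d'$, glue \emph{send} of $(d,\sigma)$ to \emph{receive} of $(d',\sigma)$.
\end{itemize}
The positive nodes form the embedded graph $G$ with each vertex expanded into a clockwise directed cycle. The negative nodes do the same for the mirror embedding. Thus the network is plane, and each half has the reachability relation of $G$. There are $\Oh(n)$ nodes in use at any time, and we recycle unused ones.

We store the two nodes of each half-edge, but not their signs. At a given corner $(d,\rho(d))$ the signs can be recovered. The vertex has degree at least three, so $\rho(d)\ne\rho^{-1}(d)$, and the positive node of $d$ is the one followed by a node of $\rho(d)$.

Inserting or deleting an edge changes $\Oh(1)$ gluings, as does a flip without mirroring. If a flip mirrors a subgraph, exchange the labels $(d,+1)$ and $(d,-1)$ for all its half-edges. This costs nothing, as labels are not stored. Inside the subgraph both $\rho$ and the signs are reversed, so the required gluings remain the same. Only $\Oh(1)$ gluings, at the corners specifying the flip, must change. We perform the ungluings first, which keeps all intermediate networks plane.

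For a query $(u,v)$, take a pendant half-edge $d_u$ at $u$ and a pendant half-edge $d_v$ at $v$. Ask whether \emph{receive} of one fixed node of $d_u$ reaches \emph{send} of either node of $d_v$.
\end{proof}

\subsection{Recursion over time}

For an interval $I$ of events, define a network $D_I$ on all nodes. Its edges are the glued pairs of stubs that are not named in $I$. Its stubs are those named in $I$, and all other stubs are dropped. It is plane and has at most $2|I|$ stubs.

\begin{lemma}\label{lem:interval}
Given a rail network of size $m$ that replaces $D_I$, and the gluings present at the start of $I$, all questions in $I$ can be answered in time $\Ot(m+|I|)$.
\end{lemma}
\begin{proof}
Compress the network to size $\Oh(|I|)$ by Theorem~\ref{thm:compress}. If $|I|=1$, it has $\Oh(1)$ vertices, and a question is answered by graph search.

Otherwise, process the two halves $J$ of $I$ in order, keeping track of the current gluings. The network $D_J$ is obtained from $D_I$ by gluing those pairs of its stubs that stay glued throughout $J$ without being named in it, and dropping the remaining stubs not named in $J$. Apply the same changes to a copy of the compressed network. The result replaces $D_J$, so it is plane, and it has size $\Oh(|I|)$. Recurse on it. Each of the $\Oh(\log|I|)$ levels of recursion below the first call takes time $\Ot(|I|)$.
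\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:offline}]
Treat the $\Oh(n)$ initial edges as insertions and apply Lemma~\ref{lem:reduction}. Split the resulting $\Ot(n+t)$ events into intervals of length at most $n$. For each interval $I$, construct $D_I$ explicitly as a rail network of size $\Oh(n)$ and apply Lemma~\ref{lem:interval}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:frechet}]
Bringmann, K\"unnemann, and Nusser~\cite{BKN21} reduce the decision problem to offline reachability in an $n\times n$ directed grid, with one diagonal per square, under $\Oh(n^4)$ activations and deactivations of vertices. The reduction takes time $\Ot(n^4)$, and their parametric search computes the distance with polylogarithmic overhead. The grid is planar, and each activation or deactivation amounts to at most six edge updates. Theorem~\ref{thm:offline} handles these in time $\Ot(n^4)$.
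\end{proof}

\section{Online Dynamic Reachability}\label{sec:online}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
Apply Lemma~\ref{lem:reduction}, and split the events produced for each batch of operations into batches of at most $b$ events. There are $\Ot(1+t/b)$ such batches. We process them in \emph{phases} of $\lceil\sqrt{n/b}\,\rceil$ batches. A stub is \emph{touched} if it has been named in the current phase, including the current batch. There are $\Oh(\sqrt{nb})$ touched stubs.

\medskip\noindent\textbf{Initialization of a phase.}
Let $H$ be the current network; its maximum degree is four. Apply Theorem~\ref{thm:sep}(a) recursively. This gives a binary tree of \emph{clusters} of depth $\Oh(\log n)$, whose root contains all nodes and whose leaves are single nodes. The \emph{cut} of a cluster $U$ consists of the $\Oh(\sqrt{|U|})$ edges of $H$ between its children.

For each cluster $U$, define a network $H_U$ on its nodes. Its edges are the untouched edges of $H$ inside $U$. Its stubs are the touched stubs in $U$ and the halves in $U$ of edges of $H$ that join $U$ to its complement. This network is plane. We store a rail network that replaces $H_U$ and has size linear in its number of stubs. It is computed from the stored networks of the two children, by gluing the untouched edges of the cut and applying Theorem~\ref{thm:compress}. A network with fewer than two stubs is replaced trivially. Since $H_U$ has at most $4|U|$ stubs, initialization takes time $\Ot(n)$.

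\medskip\noindent\textbf{Processing a batch.}
Let $I$ be the batch. Call a cluster \emph{affected} if it contains a stub named in $I$. Only affected clusters change, and we recompute their networks bottom-up. At each depth there are at most $2b$ affected clusters, and they are disjoint. By the Cauchy--Schwarz inequality, their cuts contain $\Oh(\sqrt{nb})$ edges in total.

Every stub of an affected cluster, or of a child of one, is touched or belongs to the cut of an affected ancestor. Each stub occurs in at most one cluster per depth. Hence the recomputation takes time $\Ot(\sqrt{nb})$.

The stubs of the root network are exactly the touched stubs. In a copy of it, glue the currently glued pairs that are not named in $I$, and drop the other stubs not named in $I$. The result replaces $D_I$ and has size $\Oh(\sqrt{nb})$. Lemma~\ref{lem:interval} answers the questions in time $\Ot(\sqrt{nb})$.

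\medskip\noindent\textbf{Running time.}
Spread over a full phase, initialization costs $\Ot(\sqrt{nb})$ per batch. The total time is therefore $\Ot(n+t\sqrt{n/b})$. For $b=1$, we can process a query without advancing the phase and then undo all changes it made. This gives worst-case query time $\Ot(\sqrt n)$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Offline dynamic planar reachability can be solved in near-linear total time, and the online square-root bound does not require a fixed embedding. We have not optimized the logarithmic factors.

\paragraph{Online reachability.}
The main problem left open is the following.

\begin{question}
Can online dynamic planar reachability be solved in time $n^{o(1)}$, or at least $n^{1/2-\Omega(1)}$, per operation?
\end{question}

A natural approach is to maintain the compressed network under updates. However, a single deletion can break a strongly connected component and separate many routes that previously coincided. This changes the widths of many ladders, and we do not know how to bound the resulting work. It would also be desirable to make the update bound of Theorem~\ref{thm:online} worst-case.

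\paragraph{Arbitrary emulators.}
Karczmarz and W{\l}odarczyk~\cite{KW26} ask whether an arbitrary emulator of a planar digraph can be compressed in almost-linear time for a smaller set of terminals. They also suggest restricting the emulators to a suitable class. Theorem~\ref{thm:compress} provides such a class, but it relies on the embedding. The unrestricted question remains open.

\end{document}
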